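\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathscr H}}
\newcommand{\DD}{{\mathscr D}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Rg}{{\mathfrak R}}
\newcommand{\Mg}{{\mathfrak M}}
\newcommand{\xb}{{\boldsymbol{x}}}
\newcommand{\Mb}{{\boldsymbol{M}}}
\newcommand{\Nb}{{\boldsymbol{N}}}
\newcommand{\ip}[2]{{\langle #1\mid #2\rangle}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Quantum energy inequalities imply nuclearity\\ in massive quantum field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
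\maketitle

\begin{abstract}
Nuclearity conditions limit the number of states that a quantum field theory can
accommodate in a bounded region at given energy. They are the standard route to the
split property and to thermal states, and are normally imposed as an extra axiom.
Here, nuclearity is derived from a lower bound on the stress-energy tensor. Any theory
with a mass gap that obeys a state-independent quantum dominant energy inequality is
shown to satisfy the Buchholz--Wichmann nuclearity condition, in any spacetime dimension.
If the inequality has canonical scaling, the nuclearity index obeys a bound of
Stefan--Boltzmann form. The proof rests on an estimate for the rate at which information
can cross a moving plane. Consequences include the split property for all bounded regions
of Minkowski space and, for locally covariant theories, its extension to curved spacetimes.
In two dimensions the mass gap cannot be omitted.
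\end{abstract}

\section{Introduction}

One expects a physically reasonable quantum field theory (QFT) to be stable in two senses.
Its energy density, although not positive, should not be very negative for very long; and a
bounded region should not hold too many states of given energy. The first requirement is
expressed by \emph{quantum energy inequalities} (QEIs), which originate with
Ford~\cite{Ford}, and the second by \emph{nuclearity conditions}, introduced by Buchholz
and Wichmann~\cite{BW}. In this paper we show that, for massive theories, the first implies
the second.

We begin by recalling what nuclearity says. Let $O\mapsto\Rg(O)$ be a net of local von Neumann
algebras on $n$-dimensional Minkowski space, acting on a Hilbert space $\HH$ with vacuum vector
$\Omega$ and Hamiltonian $H$. Writing $O_r=\{(t,\xb):|t|+|\xb|<r\}$, consider the maps
\begin{equation}
\Xi_{r,\beta}:\Rg(O_r)\to\HH,\qquad \Xi_{r,\beta}(B)=e^{-\beta H}B\Omega .
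\end{equation}
For $0<p\le 1$, let $\|\Xi\|_p$ be the infimum of $(\sum_i\|f_i\|^p\|\psi_i\|^p)^{1/p}$ over all
decompositions $\Xi(\cdot)=\sum_i f_i(\cdot)\psi_i$ into bounded functionals $f_i$ and vectors
$\psi_i$. The nuclearity index $\|\Xi_{r,\beta}\|_1$ is a local substitute for the partition
function, and the nuclearity condition asks that its logarithm be polynomially bounded in
$\beta^{-1}$. It entails the \emph{split property}~\cite{BDF}: a type I factor lies between
$\Rg(O)$ and $\Rg(\tilde O)$ whenever $\overline{O}\subset\tilde O$. With similar control
in $r$, it also entails the existence of equilibrium states~\cite{BJ}. Fewster~\cite{Few15}
showed that the split property can be carried to curved spacetimes in locally covariant
QFT~\cite{BFV}, taking nuclearity in a reference spacetime as the input. None of this follows
from the usual axioms, because a tower of free fields whose masses grow too slowly violates
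both nuclearity and the split property~\cite{DDFL}.

Such towers also violate QEIs, and it has been suggested that the two kinds of stability are
closely related~\cite{FOP,Few07,Few16}. The evidence comes from generalized free fields, where
both can be translated into conditions on the mass spectrum. In chiral conformal field theory,
diffeomorphism covariance is known to imply a QEI~\cite{FH}, the split property~\cite{MTW} and,
by recent work of Henriques and Tener~\cite{HT}, the trace class condition; those arguments
depend on the representation theory of the Virasoro algebra. We know of no earlier derivation
of nuclearity from a QEI for general theories.

Our main result, Theorem~\ref{thm:nuc}, supplies one. Suppose that the theory has a mass gap,
and that averages of its stress-energy tensor over spacetime cubes of side $\tau$ obey the
dominant energy condition up to an error $q(\tau)=c_q(\tau^{-k}+\tau^{-n})$, for some $k\ge n$.
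Then, for every $0<p\le 1$,
\begin{equation}\label{eq:main}
\|\Xi_{r,\beta}\|_p\le\exp\left(C_p\,r^{n-1}\beta^{1-k}\right)\qquad(0<\beta\le1\le r).
\end{equation}
The exponent has the form (volume)$\times\beta\times$(pressure), with the QEI bound
$q(\beta)$ in the role of the pressure. For the canonical value $k=n$, this is the
Stefan--Boltzmann law. We assume no Lagrangian, particle structure or scaling limit,
and no form of the split property.

The idea is to sweep a plane through space and to monitor how much can be learned about an
ensemble of states from observations on one side of it. The plane can be moved by the total
momentum, but also by any operator that agrees with the momentum near the plane. A QEI allows
most of the energy lying away from the plane to be subtracted from the null components of the
momentum, at a small cost in positivity. As a flow with positive generator can transport
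information only at a rate bounded by its energy, one obtains a local bound on the entropy
density.

Bounds of this last type go back to Bremermann and Bekenstein~\cite{Bek}, and the use of
relative entropy for Bekenstein bounds to Casini~\cite{Cas} (see also~\cite{Longo}). The work
closest to our Section~\ref{sect:flow} concerns the quantum null energy condition, namely
Wall's `ant' argument~\cite{Wall} and the theorems of Ceyhan and Faulkner~\cite{CF} and of
Hollands and Longo~\cite{HL}; see also~\cite{HLM}. We borrow the sum rule of~\cite{CF}. Our
Theorem~\ref{thm:flow} replaces the ant formula, and applies to mixed states and to generators
with no invariant vector. Entropy inequalities have previously been used to constrain negative
energy~\cite{BC,Wall}; here the implication runs the other way.

Section~\ref{sect:prelim} states the assumptions, constructs local momentum operators and
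collects facts about relative entropy. Section~\ref{sect:main} proves~\eqref{eq:main} and
draws consequences in flat and curved spacetimes. Section~\ref{sect:models} discusses the
hypotheses, and Section~\ref{sect:summary} lists what remains open.

\section{Preliminaries}\label{sect:prelim}

\subsection{Massive theories obeying a QEI}\label{sect:axioms}

Fix $n\ge2$ and write $d=n-1$. The net $\Rg$ is assumed to be isotonous, Einstein causal, and
covariant under a strongly continuous unitary representation $U(x)=e^{iP_\mu x^\mu}$ of the
translations, with spectrum in the closed forward cone. The unit vector $\Omega$ is cyclic for
the net and spans the kernel of $H=P^0$, and $\omega$ denotes its state. We assume a
\emph{mass gap}: $H$ has no spectrum in $(0,m)$ for some $m>0$. Lorentz covariance is not needed.

Let $W=\{x^1>|t|\}$, and let $\Mg_x$ be the von Neumann algebra generated by the local algebras
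of regions within $W+x$. For $a\in\RR$ we abbreviate $\Mg_{ae_1}$ to $\Mg_a$, where $e_1$ is the
unit vector along the $x^1$-axis. Three standard consequences of the assumptions will be used:
the net is irreducible, $\Omega$ is cyclic and separating for each $\Mg_x$, and $U(ae_1)$ tends
weakly to the projection onto $\Omega$ as $a\to\infty$.

A local operator $B$ is \emph{smooth} if $x\mapsto U(x)BU(x)^*$ is smooth in norm. The vectors
$B\Omega$, with $B$ smooth and local, form a dense translation-invariant subspace $\DD_0$ of
$\DD=\bigcap_j\mathrm{Dom}\,H^j$. Hence $\DD_0$ is a core for every component of the momentum.

\begin{definition}\label{def:T}
A \emph{stress-energy tensor} is a family of operator-valued distributions $T^{\mu\nu}$ with
domain $\DD$, giving symmetric operators for real test functions, such that:
\begin{itemize}
\item[\rm(T1)] $T^{\mu\nu}$ is translation covariant, $\partial_\mu T^{\mu\nu}=0$,
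$\omega(T^{\mu\nu}(f))=0$, and for some $j$ the norm $\|T^{\mu\nu}(f)(1+H)^{-j}\|$ is bounded by a
Schwartz seminorm of $f$;
\item[\rm(T2)] the closure of $\sum_{\mu,\nu}T^{\mu\nu}(f_{\mu\nu})$ is affiliated with $\Rg(O)$
whenever the real test functions $f_{\mu\nu}$ are supported in a double cone $O$;
\item[\rm(T3)] $[T^{0\nu}(\kappa\otimes\zeta),B]\Omega=P^\nu B\Omega$ whenever $B\in\Rg(O_r)$ is
smooth, $\kappa\in C_0^\infty(-t_0,t_0)$ has unit integral, and $\zeta\in C_0^\infty(\RR^d)$
equals $1$ for $|\xb|\le r+t_0$.
\end{itemize}
\end{definition}

Let $\Lc$ be the set of the $2d$ null covectors $dt\pm dx^i$. For $\ell\in\Lc$, the operator
$P_\ell=\ell_\mu P^\mu$ is positive. The classical dominant energy condition would require
$T^{\mu\nu}\ell_\mu\ell'_\nu\ge0$, and we use the following quantum version (cf.~\cite{FP}).

\begin{definition}\label{def:QEI}
The stress-energy tensor obeys a \emph{QEI of order $k\ge n$} if there are $c_q>0$ and an integer
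$s\ge 1$ such that
\begin{equation}\label{eq:QEI}
T^{\mu\nu}(g^2)\ell_\mu\ell'_\nu\ge-\tau^nq(\tau),\qquad q(\tau):=c_q(\tau^{-k}+\tau^{-n}),
\end{equation}
on $\DD$, for all $\ell,\ell'\in\Lc$, all $\tau>0$, and all real $g\in C_0^\infty(\RR^n)$ that are
supported in a cube of side $\tau$ and obey $|\partial^\alpha g|\le\tau^{-|\alpha|}$ for
$|\alpha|\le s$.
\end{definition}

These assumptions are in force until the end of Section~\ref{sect:main}. Constants $c,C$ may
change from line to line. They depend only on the theory and on fixed auxiliary functions,
unless a further dependence is shown by a subscript. Our first lemma records familiar effects
of the mass gap; for the time smearing in (a), compare~\cite{Req}.

\begin{lemma}\label{lem:gap}
(a) For $a\ge1$ there are operators $Y_a^\nu=T^{0\nu}(f_a)$, with $f_a$ real and supported in
$O_a$, such that
\begin{equation}
\|(P^\nu-Y_a^\nu)B\Omega\|\le C\|B\|e^{-ca}
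\end{equation}
for all smooth $B\in\Rg(O_r)$ with $4r\le a$.

(b) For $\xi\in\DD_0$, the expectation value $\langle T^{\mu\nu}(t,\xb)\rangle_\xi$ is a smooth
function. It decays faster than any power of $|\xb|$ in the region $|t|\le|\xb|/2$, and
$\int\langle T^{0\nu}(0,\xb)\rangle_\xi\,d\xb=\langle P^\nu\rangle_\xi$.
\end{lemma}
\begin{proof}
(a) Fix $\kappa\in C_0^\infty(-\frac18,\frac18)$ with unit integral, and $\zeta$ equal to $1$ for
$|\xb|\le\frac12$ and supported in $|\xb|\le\frac23$. Let $\mu_a$ be the $j$-fold convolution of
the uniform probability measure on $[-e/m,e/m]$, where $j=\lfloor ma/(8e)\rfloor$, and set
$f_a=(\kappa*\mu_a)\otimes\zeta(\cdot/a)$. Then
$Y_a^\nu\Omega=\hat\mu_a(H)T^{0\nu}(\kappa\otimes\zeta(\cdot/a))\Omega$. By (T1), the vector on
which $\hat\mu_a(H)$ acts is orthogonal to $\Omega$ and has norm polynomially bounded in $a$. As
$|\hat\mu_a|\le e^{-j}$ on $[m,\infty)$, we have $\|Y^\nu_a\Omega\|\le Ce^{-ca}$. Finally,
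$(P^\nu-Y_a^\nu)B\Omega=-BY_a^\nu\Omega$ by (T3).

(b) Smoothness follows from the energy bound in (T1)~\cite{FrHe}. If $\xi=B\Omega$ and $x$ is
spacelike to the localization region of $B$, then (T2) gives
$\langle T^{\mu\nu}(x)\rangle_\xi=\ip{B^*B\Omega}{T^{\mu\nu}(x)\Omega}$. This is a truncated
two-point function, which decays rapidly by the cluster theorem for massive
theories~\cite{AHR}. By this decay and conservation, $\langle Y_a^\nu\rangle_\xi$ tends to the
stated integral as $a\to\infty$; by (a), it also tends to $\langle P^\nu\rangle_\xi$.
\end{proof}

\subsection{Local momentum operators}

We will average the flux of momentum over a family of Cauchy surfaces whose thickness varies
from place to place. A smooth function $\tau$ on $\RR^d$ with $\inf\tau>0$ is called
\emph{$\gamma$-slow} if
\begin{equation}
|\partial^\alpha\tau|\le\gamma\,\tau^{1-|\alpha|}\qquad(1\le|\alpha|\le s+1).
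\end{equation}
Fix a real $\kappa\in C_0^\infty(-1,1)$ with $\int\kappa^2=1$, and put
$\theta_\tau(t,\xb)=\int_{-\infty}^{t/\tau(\xb)}\kappa^2$. If $\tau$ is $(4d)^{-1}$-slow and $w$ is
a bounded smooth function on $\RR^d$, we define
\begin{equation}
P_\ell^\tau(w)=\int w(\xb)\,(\partial_\mu\theta_\tau)\,T^{\mu\nu}\ell_\nu\,d^nx .
\end{equation}
The integrand is supported where $|t|\le\tau(\xb)\le\tau(0)+|\xb|/4$. By
Lemma~\ref{lem:gap}(b), $P_\ell^\tau(w)$ is therefore a quadratic form on $\DD_0$; it is an
operator on $\DD$ if $w$ has compact support. Replacing $\ell$ by $dt$ defines $H^\tau(w)$, which
is the average of $P^\tau_\ell(w)$ over $\ell=dt\pm dx^i$, for any fixed $i$.

\begin{lemma}\label{lem:flux}
Let $\tau$ and $\tilde\tau$ be $(4d)^{-1}$-slow. The following hold on $\DD_0$.

(a) $P_\ell^\tau(1)=P_\ell$, and $P_\ell^\tau(w)=P_\ell^{\tilde\tau}(w)$ if $\tau=\tilde\tau$ on
$\supp\nabla w$.

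(b) Let $\sigma=1$, or $\sigma=\min(\tau,A)$ for some $A>0$. If $g$ is real and smooth, with
$|\partial^\alpha g|\le K\sigma^{1/2}\tau^{-|\alpha|}$ for $|\alpha|\le s$, then
\begin{equation}
P_\ell^\tau(g^2)\ge-CK^2\int\sigma\,q(\tau)\,d\xb .
\end{equation}
If $g$ has compact support, $P_\ell^\tau(g^2)$ is also bounded below on $\DD$.
\end{lemma}
\begin{proof}
(a) Both statements follow from the divergence theorem and Lemma~\ref{lem:gap}(b). For the
second, note that $w\,d(\theta_\tau-\theta_{\tilde\tau})=d(w(\theta_\tau-\theta_{\tilde\tau}))$.

(b) Because $|\nabla\tau|\le\frac14$, there is a partition of unity $\sum_j\eta_j^2=1$ with the
following properties \cite[\S1.4]{Hor}. Each $\eta_j$ is supported in the ball of radius
$\tau_j=\tau(\xb_j)$ about a point $\xb_j$, these balls have bounded overlap, and
$|\partial^\alpha\eta_j|\le C\tau_j^{-|\alpha|}$ for $|\alpha|\le s$. On the $j$th ball, $\tau$,
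$q(\tau)$ and $\sigma$ are comparable to their values $\tau_j$, $q(\tau_j)$ and $\sigma_j$ at the
centre. Now
\begin{equation}
d\theta_\tau=\frac{\kappa(t/\tau)^2}{\tau}\sum_{i,\pm}b_{i\pm}\,(dt\pm dx^i),\qquad
b_{i\pm}=\frac1{2d}\mp\frac{t\,\partial_i\tau}{2\tau},
\end{equation}
and $b_{i\pm}\ge1/(4d)$ for $|t|\le\tau$. Hence $P_\ell^\tau(g^2)$ is a sum over $j,i,\pm$ of terms
$T^{\mu\nu}(f^2)\ell'_\mu\ell_\nu$, in which $\ell'=dt\pm dx^i$ and
$f=\eta_jg\,\kappa(t/\tau)(b_{i\pm}/\tau)^{1/2}$. This function is supported in a cube of side
$4\tau_j$ and obeys $|\partial^\alpha f|\le CK(\sigma_j/\tau_j)^{1/2}\tau_j^{-|\alpha|}$ for
$|\alpha|\le s$. By~\eqref{eq:QEI}, the corresponding term is at least
$-CK^2\sigma_jq(\tau_j)\tau_j^d$, and summing over $j$ gives the claim. If $g$ has compact support,
only finitely many terms occur.
\end{proof}

Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,3]$ and to $\pi/2$ on
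$[4,\infty)$. Given $\tau$ and $a\in\RR$, define
\begin{equation}\label{eq:uv}
u_a=\sin^2\vartheta(y),\qquad v_a=\sin^2\vartheta(-y),\qquad y=\frac{x^1-a}{\tau(\xb)} .
\end{equation}
Thus $u_a$ and $v_a$ select the regions to the right and left of the plane $x^1=a$, while
$1-u_a-v_a$ takes values in $[0,1]$ and vanishes for $|x^1-a|\ge4\tau$. The next lemma says that the
momentum on either side is observable on that side, and is almost dominated by the total
momentum.

\begin{lemma}\label{lem:local}
There is a constant $\gamma\in(0,(4d)^{-1}]$ with the following property. Let $\tau$ be
$\gamma$-slow with $\int q(\tau)\,d\xb<\infty$, and put $h_0=\frac12\inf\tau$. Then there is a
measurable function $a\mapsto Q_a\in[0,\infty)$ obeying
\begin{equation}\label{eq:Qint}
\int_IQ_a\,da\le C\int\min(\tau,|I|)\,q(\tau)\,d\xb
\end{equation}
for all intervals $I$, such that, for every $a\in\RR$ and $\ell\in\Lc$:
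\begin{itemize}
\item the expectation values of $P_\ell^\tau(u_a)-Q_a$ in any finite set of unit vectors of $\DD_0$
can be approximated arbitrarily well by those of a bounded self-adjoint $Y\in\Mg_{a+h_0}$ with
$Y\le P_\ell$;
\item the same holds for $P_\ell^\tau(v_a)-Q_a$, with $Y\in\Mg_a'$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a smooth even function $\lambda$, equal to $1$ on $[-1,1]$, with $1\le\lambda\le2$ on $[-2,2]$
and $\lambda(z)=|z|$ for $|z|\ge2$. Set $\tau_a=\tau\lambda(\gamma y)$, with $y$ as
in~\eqref{eq:uv}. Where $\gamma|y|\ge2$ we have $\tau_a=\gamma|x^1-a|$. Elsewhere, $\tau_a$ is
comparable to $\tau$, and is a smooth function of $\tau$ and $\gamma(x^1-a)$, homogeneous of degree
one. The chain rule therefore shows that $\tau_a$ is $C\gamma$-slow, with $C$ independent of
$\gamma\le1$. We fix $\gamma\le(4d)^{-1}$ so that $C\gamma\le(4d)^{-1}$. Then $\tau_a=\tau$ for
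$|y|\le4$, so $P_\ell^{\tau_a}(u_a)=P_\ell^\tau(u_a)$ by Lemma~\ref{lem:flux}(a).

Let $\vartheta_R(\xb)=\vartheta(5-|\xb|/R)$ and $Y_R=P_\ell^{\tau_a}(u_a\sin^2\vartheta_R)$. On
$\DD_0$, the expectation values of $Y_R$ tend to those of $P_\ell^\tau(u_a)$ as $R\to\infty$. We have
\begin{equation}
1-u_a\sin^2\vartheta_R=\cos^2\vartheta(y)+\sin^2\vartheta(y)\cos^2\vartheta_R .
\end{equation}
For $R\ge\tau_a(0)$, both terms on the right are squares of functions whose derivatives obey
$|\partial^\alpha g|\le C\tau_a^{-|\alpha|}$, because $\tau_a=\tau$ where $\vartheta(y)$ varies and
$\tau_a\le2R$ where $\vartheta_R$ varies. Lemma~\ref{lem:flux} now gives
\begin{equation}\label{eq:YR}
Y_R\le P_\ell+Q_a\quad\text{on }\DD_0,\qquad Q_a:=C\int q(\tau_a)\,d\xb .
\end{equation}
As $q(\tau_a)\le\lambda(\gamma y)^{-2}q(\tau)$, the number $Q_a$ is finite, and~\eqref{eq:Qint}
follows on integrating first over $a$.

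On the support of $u_a$ we have $y\ge3$, and hence $\tau_a\le\frac23(x^1-a)$. The test functions
defining $Y_R$ are therefore supported where $x^1-a-|t|\ge\tau$, and so in a double cone $O$
within $W+(a+h_0)e_1$. By Lemma~\ref{lem:flux}(b), $Y_R$ is bounded below on $\DD$. Its closure
commutes with all unitaries in $\Rg(O)'$ by (T2), and so does its Friedrichs extension $\hat Y_R$.
Hence $Y=\min(\hat Y_R,j)-Q_a$ is a bounded element of $\Mg_{a+h_0}$ for each $j$. It obeys
$Y\le P_\ell$, by~\eqref{eq:YR} and because $\DD_0$ is a core. Taking $R$ large, and then $j$ large,
proves the first statement. The second is its mirror image, combined with Einstein causality.
\end{proof}

\subsection{Relative entropy}

Let $\varphi$ and $\omega$ be normal states on a von Neumann algebra $\Mg$ in standard form, with
$\omega$ faithful. Let $\Phi$ and $\Omega$ be their vectors in the natural cone, and let
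$D=\Delta_{\Omega,\Phi}$ be the relative modular operator, so that
$\|D^{1/2}X\Phi\|^2=\omega(X(\supp\varphi)X^*)$ for $X\in\Mg$. Araki's relative entropy
$S(\varphi\|\omega)\in[0,\infty]$ is the mean of $-\log D$ in the vector $\Phi$. We use the following
standard properties~\cite{OP}. Relative entropy, which is defined also for nonfaithful second
arguments, is jointly convex and decreases under normal unital completely positive maps. If
$\varphi\le K\omega$ then $S(\varphi\|\omega)\le\log K$. If $\varphi=N^{-1}\sum_{i=1}^N\varphi_i$,
then Donald's identity holds:
\begin{equation}\label{eq:Donald}
\frac1N\sum_iS(\varphi_i\|\omega)=S(\varphi\|\omega)+\frac1N\sum_iS(\varphi_i\|\varphi).
\end{equation}

Parts (a) and (b) of the next lemma constitute the quantum Stein lemma~\cite{HP,ON,JOPS}. We
include a proof that covers arbitrary von Neumann algebras.

\begin{lemma}\label{lem:Stein}
(a) If $\lambda<S(\varphi\|\omega)$, there are projections $E_j\in\Mg^{\otimes j}$ with
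$\varphi^{\otimes j}(E_j)\to1$ and $\omega^{\otimes j}(E_j)\le e^{-j\lambda}$.

(b) If $\mu>S(\varphi\|\omega)$, the positive part of $\varphi^{\otimes j}-e^{j\mu}\omega^{\otimes j}$
tends to zero in norm.

(c) If $\varphi\le K\omega$, then $S(\varphi\|\omega)\le2\sqrt K\,\|\varphi-\omega\|$.
\end{lemma}
\begin{proof}
Denote $j$-fold tensor powers by a subscript. In the vector $\Phi_j$, the operator $-\log D_j$ is
distributed as a sum of independent copies of $-\log D$, whose negative part is integrable because
$\|D^{1/2}\Phi\|\le1$. Hence $-j^{-1}\log D_j\to S(\varphi\|\omega)$ in probability.

(a) With $t=e^{-j\lambda}$, the spectral theorem gives Kosaki's formula (see~\cite{OP})
\begin{equation}
\ip{\Phi_j}{D_j(D_j+t)^{-1}\Phi_j}=\inf_{X\in\Mg^{\otimes j}}
\left\{\|(1-X)\Phi_j\|^2+t^{-1}\omega_j(XX^*)\right\}.
\end{equation}
The left-hand side tends to zero. So there are $\delta_j\to0+$ and $X_j$ with
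$\|(1-X_j)\Phi_j\|\le\delta_j$ and $\omega_j(X_jX_j^*)\le\delta_j^2t$. Let $E_j$ be the spectral
projection of $X_jX_j^*$ for $[\delta_j^2,\infty)$. Then $\omega_j(E_j)\le t$ and
$\|(1-E_j)\Phi_j\|\le\delta_j+\|(1-E_j)X_j\|\le2\delta_j$.

(b) Choose $\mu'$ with $S(\varphi\|\omega)<\mu'<\mu$, and let $\Pi_j$ be the spectral projection of
$D_j$ for $[e^{-j\mu'},\infty)$. Uniformly over projections $E\in\Mg^{\otimes j}$,
\begin{align}
\varphi_j(E)&\le\|(1-\Pi_j)\Phi_j\|+\|\Pi_jE\Phi_j\|\le o(1)+e^{j\mu'/2}\omega_j(E)^{1/2}\nonumber\\
&\le o(1)+e^{j\mu}\omega_j(E)+\tfrac14e^{j(\mu'-\mu)}.
\end{align}

(c) Here $\Phi=X\Omega$ for some $X\in\Mg$ with $\|X\|\le\sqrt K$, and
$\Delta_{\Phi,\Omega}^{1/2}\Phi=JX^*\Phi$, where $J$ is the modular conjugation. By Jensen's
inequality,
\begin{equation}
S(\varphi\|\omega)=\ip{\Phi}{\log\Delta_{\Phi,\Omega}\,\Phi}
\le2\log\ip{\Phi}{\Delta_{\Phi,\Omega}^{1/2}\Phi}=2\log\varphi(X).
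\end{equation}
As $\omega(X)=\ip{\Omega}{\Phi}\le1$, we have $\varphi(X)\le1+\sqrt K\|\varphi-\omega\|$.
\end{proof}

\section{Main Results}\label{sect:main}

\subsection{Entropy loss under half-sided flows}\label{sect:flow}

Our starting point is a general statement about von Neumann algebras. Note that the invariant
state need not arise from an invariant vector.

\begin{theorem}\label{thm:flow}
Let $\Mg$ be a concretely represented von Neumann algebra with a faithful normal state $\omega$.
Let $Z\ge0$ be self-adjoint, and let $V(t)=e^{itZ}$ or $V(t)=e^{-itZ}$. Suppose that
$\alpha_t=\Ad V(t)$ maps $\Mg$ into itself and preserves $\omega$, for all $t\ge0$. If $\Psi$ is a
unit vector in the form domain of $Z$, inducing the state $\varphi$ on $\Mg$, then
\begin{equation}
S(\varphi\|\omega)\le S(\varphi\circ\alpha_h\|\omega)+2\pi h\,\langle Z\rangle_\Psi\qquad(h>0).
\end{equation}
\end{theorem}
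\begin{proof}
We take $V(t)=e^{itZ}$; for the other sign, reflect the complex plane in what follows. It suffices
to show that $\lambda-\mu\le2\pi h\langle Z\rangle_\Psi$ whenever
$S(\varphi\circ\alpha_h\|\omega)<\mu<\lambda<S(\varphi\|\omega)$. Denote tensor powers by a subscript
$j$, and let $Z_j$ be the generator of $V_j$.

The vector $V_j(h)^*\Psi_j$ induces the state $(\varphi\circ\alpha_h)_j$. By
Lemma~\ref{lem:Stein}(b), this state is at most $e^{j\mu}\omega_j+\epsilon_j$, where the
$\epsilon_j$ are positive functionals tending to zero in norm. Let $\Omega^{(1)}$ and
$\Omega^{(2)}$ be GNS vectors for these two summands. There is a contraction $\Gamma$, intertwining
the actions of $\Mg^{\otimes j}$, with $\Gamma(\Omega^{(1)}\oplus\Omega^{(2)})=V_j(h)^*\Psi_j$. The
vectors $\xi_j=\Gamma(\Omega^{(1)}\oplus0)$ then obey
\begin{equation}
\|V_j(h)\xi_j-\Psi_j\|\to0,\qquad\|X\xi_j\|^2\le e^{j\mu}\omega_j(X^*X)\quad(X\in\Mg^{\otimes j}).
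\end{equation}
Take $E_j$ as in Lemma~\ref{lem:Stein}(a), and consider
\begin{equation}
F_j(z)=E_j\,e^{-izZ_j}V_j(h)\xi_j .
\end{equation}
This function is continuous on the closed lower half-plane, holomorphic inside, and bounded by
$\|\xi_j\|=1+o(1)$. For real $z\ge h$, the invariance of $\omega$ gives
\begin{equation}
\|F_j(z)\|^2=\|\alpha_{z-h}^{\otimes j}(E_j)\xi_j\|^2\le e^{j\mu}\omega_j(E_j)\le e^{-j(\lambda-\mu)}.
\end{equation}
Seen from $-i/j$, the half-line $[h,\infty)$ has harmonic measure $\pi^{-1}\arctan(1/(jh))$. The
two-constants theorem therefore yields
\begin{equation}
\limsup_{j\to\infty}\|F_j(-i/j)\|\le\exp\left(-\frac{\lambda-\mu}{2\pi h}\right).
\end{equation}
On the other hand, since $\|E_j\Psi_j-\Psi_j\|\to0$, Jensen's inequality gives
\begin{equation}
\mathrm{Re}\,\ip{\Psi_j}{F_j(-i/j)}=\ip{\Psi}{e^{-Z/j}\Psi}^j+o(1)\ge e^{-\langle Z\rangle_\Psi}+o(1).
\end{equation}
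Comparing the last two bounds completes the proof.
\end{proof}

We apply this to wedge algebras. By an \emph{ensemble} we mean a finite family of unit vectors
$\psi_i=B_i\Omega$ $(1\le i\le N)$, with $B_i$ smooth and local. Their states are denoted
$\varphi_i$, and we write $\varphi=N^{-1}\sum_i\varphi_i$, using the same symbols for expectation
values of quadratic forms. Let $S_x(\varphi)$ be the relative entropy of $\varphi$ with respect to
the vacuum on $\Mg_x$.

The null vectors $l_\pm=(\pm1,1,0,\dots,0)$ translate $W$ into itself, and
\begin{equation}
U(tl_\pm)=e^{\pm itP_\pm},\qquad P_\pm=H\mp P^1\ge0 .
\end{equation}

\begin{proposition}\label{prop:twosided}
For any ensemble, $S_x(\varphi)$ is finite for all $x$. Let $y=x+hl_\pm$ with $h>0$, and let $Y$ be a
bounded self-adjoint operator with $Y\le P_\pm$.

(a) If $Y\in\Mg_x'$, then $S_x(\varphi)-S_y(\varphi)\le2\pi h\,\varphi(P_\pm-Y)$.

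(b) If $Y\in\Mg_y$, then $S_x(\varphi)-S_y(\varphi)\ge2\pi h\,\varphi(Y)$.
\end{proposition}
\begin{proof}
We work on $\HH\otimes\CC^N$ with the purification $\Psi=N^{-1/2}\sum_i\psi_i\otimes\varepsilon_i$,
where $(\varepsilon_i)$ is the standard basis. The commutant of $\Mg_x\otimes1$ is
$\Mg_x'\otimes M_N(\CC)$. On this commutant, let $\varphi'$ be the state of $\Psi$, let
$\nu=\omega\otimes\mathrm{tr}$ with the normalized trace, and put $S'_x=S(\varphi'\|\nu)$. Write
$S_x=S_x(\varphi)$ and $Z=P_\pm-Y\ge0$.

If $Y\in\Mg_x'$, the Trotter formula shows that $e^{\pm itZ}$ and $U(tl_\pm)$ induce the same
endomorphism of $\Mg_x$ for $t\ge0$. Theorem~\ref{thm:flow} then gives the first of the inequalities
\begin{equation}\label{eq:two}
S_x\le S_y+2\pi h\,\varphi(Z),\qquad S'_y\le S'_x+2\pi h\,\varphi(Z).
\end{equation}
The second holds if $Y\in\Mg_y$, by the same argument applied to $e^{\mp itZ}\otimes1$ and
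$\Mg_y'\otimes M_N(\CC)$.

If $W+x$ lies far enough to the right, all the $B_i$ commute with $\Mg_x$, so
$\varphi\le\max_i\|B_i\|^2\,\omega$ there. If it lies far enough to the left, all the $B_i$ belong to
$\Mg_x$, and the Cauchy--Schwarz inequality gives $\varphi'\le\sum_i\|B_i\|^2\,\nu$. As
$l_++l_-=2e_1$, it follows from~\eqref{eq:two} with $Y=0$ that $S_x$ and $S'_x$ are finite for all
$x$. This proves (a).

Part (b) follows from the second inequality in~\eqref{eq:two} and the sum rule
\begin{equation}\label{eq:sum}
(S_x-S'_x)-(S_y-S'_y)=2\pi h\,\varphi(P_\pm).
\end{equation}
For $N=1$ this is in~\cite{CF}; we give the argument in the presence of the factor $\CC^N$. Let
$\Delta_x$ be the modular operator of $(\Mg_x,\Omega)$. The spatial derivative $d\omega/d\nu$ of
Connes~\cite{Connes} equals $N\Delta_x\otimes1$. Complete $\varphi$ and $\varphi'$ to faithful normal
functionals $\tilde\varphi$ and $\tilde\varphi'$ by adding functionals with complementary supports.
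Then $d\tilde\varphi/d\tilde\varphi'$ fixes $\Psi$, and
\begin{equation}\label{eq:cocycle}
(d\tilde\varphi/d\tilde\varphi')^{it}=z_t\,z'_{-t}\,(d\omega/d\nu)^{it},
\end{equation}
where $z_t=[D\tilde\varphi:D\omega]_t$ and $z'_t=[D\tilde\varphi':D\nu]_t$ are the unitary Connes
cocycles. The function $\ip{\Psi}{z_t\Psi}$ is the characteristic function of the integrable variable
$-\log D$ whose mean is $S_x$. It therefore equals $1+itS_x+o(t)$, and likewise
$\ip{\Psi}{z'_t\Psi}=1+itS'_x+o(t)$.

Say that a family of unitaries $u_t$ has \emph{slope} $c\in\RR$ if $\ip{\Psi}{u_t\Psi}=1+itc+o(t)$.
In that case $\|(u_t-1)\Psi\|^2$ and $\|(u_t^*-1)\Psi\|^2$ are $o(t)$, so slopes add under
multiplication. By~\eqref{eq:cocycle}, $\Delta_x^{it}\otimes1$ has slope $S'_x-S_x-\log N$. Hence the
left-hand side of~\eqref{eq:sum} is the slope of $\Delta_x^{-it}\Delta_y^{it}\otimes1$. Borchers'
theorem~\cite{Bor} states that $\Delta_x^{-it}U(hl_\pm)\Delta_x^{it}=U(e^{\pm2\pi t}hl_\pm)$. Since
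$\Delta_y=U(hl_\pm)\Delta_xU(hl_\pm)^*$, we obtain
\begin{equation}
\Delta_x^{-it}\Delta_y^{it}=\exp\left(\pm i(e^{\pm2\pi t}-1)hP_\pm\right),
\end{equation}
which has slope $2\pi h\,\varphi(P_\pm)$, as required.
\end{proof}

\subsection{The flow of information across a plane}

The information about the label $i$ that is available in $\Mg_a$ is measured by the \emph{Holevo
quantity}
\begin{equation}\label{eq:Holevo}
\chi(a)=\frac1N\sum_iS(\varphi_i|_{\Mg_a}\|\varphi|_{\Mg_a})=\frac1N\sum_iS_a(\varphi_i)-S_a(\varphi),
\end{equation}
where we have used~\eqref{eq:Donald}. The QEI shows that the rate at which $\chi$ decreases is
controlled by the energy near the plane $x^1=a$ alone.

\begin{theorem}\label{thm:info}
Let $\tau$ and $Q_a$ be as in Lemma~\ref{lem:local}. For any ensemble and any $a_1<a_2$,
\begin{align}
S_{a_1}(\varphi)-S_{a_2}(\varphi)&\ge2\pi\int_{a_1}^{a_2}
\left(\varphi(H^\tau(u_a))-Q_a\right)da,\label{eq:lower}\\
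\chi(a_1)-\chi(a_2)&\le2\pi\int_{a_1}^{a_2}
\left(\varphi(H^\tau(1-u_a-v_a))+2Q_a\right)da.\label{eq:info}
\end{align}
\end{theorem}
\begin{proof}
Pass from $\Mg_a$ to $\Mg_{a+h}$ by two null translations, through $\frac12hl_+$ and $\frac12hl_-$,
and note that $P_++P_-=2H$. Proposition~\ref{prop:twosided}(a) with $Y=0$, together with
monotonicity, shows that $a\mapsto S_a(\varphi)$ is Lipschitz continuous. For $h\le h_0$ we may also
apply both parts of the proposition to each null translation, with the operators supplied by
Lemma~\ref{lem:local}. This gives
\begin{equation}\label{eq:both}
\varphi(H^\tau(u_a))-Q_a\le\frac{S_a(\varphi)-S_{a+h}(\varphi)}{2\pi h}
\le\varphi(H^\tau(1-v_a))+Q_a .
\end{equation}
Letting $h\to0+$ in the left-hand inequality and integrating yields~\eqref{eq:lower}. Each
$\varphi_i$ is itself the state of an ensemble, so it obeys the right-hand inequality. Integrate that
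inequality, average over $i$ and subtract~\eqref{eq:lower}; by~\eqref{eq:Holevo}, the result
is~\eqref{eq:info}.
\end{proof}

The same results hold with $e_1$ replaced by any of the $2d$ unit vectors $\pm e_i$.

\subsection{Counting localized states}

To count states, we must know that the information is essentially all present at the start of the
sweep and absent at the end. This is where the mass gap matters.

\begin{lemma}\label{lem:ends}
Consider an ensemble of orthonormal vectors $\psi_i=B_i\Omega$, with $B_i\in\Rg(O_r)$, $r\ge1$ and
$\|B_i\|\le e^L$. There is a constant $C_1\ge4$, depending only on the theory, such that
$A=C_1(L+r)$ obeys
\begin{equation}
\chi(A)\le1,\qquad\chi(-A)\ge\tfrac34\log N-\log2 .
\end{equation}
\end{lemma}
\begin{proof}
Note that $L\ge0$. For $a\ge4r$, Lemma~\ref{lem:gap}(a) gives
$\|(P^1-Y_a^1)\psi_i\|\le\delta(a):=Ce^{L-ca}$. The closure of $Y_a^1$ is affiliated with $\Rg(O_a)$,
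which commutes with $\Mg_a$ and is contained in $\Mg_{-a}$.

Let $X\in\Mg_A$ and put $X_h=U(he_1)XU(he_1)^*$. The derivative of $\varphi_i(X_h)$ is
$-i\varphi_i([P^1,X_h])$ in the sense of forms, and in this expression we may replace $P^1$ by
$P^1-Y^1_{A+h}$. The derivative is therefore bounded by $2\|X\|\delta(A+h)$. As $h\to\infty$,
$\varphi_i(X_h)=\ip{B_i^*B_i\Omega}{U(he_1)X\Omega}$ tends to $\omega(X)$. Hence
$\|\varphi_i-\omega\|\le Ce^{L-cA}$ on $\Mg_A$, where also $\varphi_i\le e^{2L}\omega$.
Lemma~\ref{lem:Stein}(c) gives $S_A(\varphi_i)\le Ce^{2L-cA}$, which is at most $1$ if $C_1$ is large
enough. By~\eqref{eq:Holevo}, $\chi(A)\le1$.

For the other end, let $G(a)$ be the supremum of $N^{-1}\sum_i\varphi_i(E_i)$ over positive
$E_i\in\Mg_{-a}$ with $\sum_iE_i\le1$. This is the best probability of identifying $i$ by a
measurement in $\Mg_{-a}$. It increases with $a$, and tends to $1$ by irreducibility and Kaplansky's
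density theorem, because the $\psi_i$ are orthonormal. Let $Y\in\Mg_{-a}$ be self-adjoint and put
$u=e^{ihP^1}e^{-ihY}$. Then $u^*\Mg_{-a-h}u=\Mg_{-a}$, so
\begin{equation}
G(a+h)-G(a)\le2\max_i\|(u-1)\psi_i\|=2h\max_i\|(P^1-Y)\psi_i\|+o(h).
\end{equation}
The choice $Y=0$ shows that $G$ is Lipschitz continuous. Next, compress the closure of $Y_a^1$ by
spectral projections of its modulus. This gives bounded self-adjoint elements of $\Rg(O_a)$ that
approximate $Y_a^1$ on each $\psi_i$. Hence $G'(a)\le2\delta(a)$ for almost all $a\ge4r$, and
$G(A)\ge3/4$ if $C_1$ is large enough.

Finally, take any admissible family $E_i\in\Mg_{-A}$. By monotonicity and joint convexity, $\chi(-A)$
is at least the relative entropy of the Bernoulli distributions with parameters
$N^{-1}\sum_i\varphi_i(E_i)$ and $N^{-1}\sum_i\varphi(E_i)\le1/N$. Therefore
$\chi(-A)\ge G(A)\log N-\log2$.
\end{proof}

\begin{theorem}\label{thm:count}
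There are constants $c_0,\epsilon_0>0$ such that the following holds whenever
$0<\epsilon\le\epsilon_0$ and $0<b\le1\le r$. Let $B_1,\dots,B_N\in\Rg(O_r)$ be smooth, with
$\|B_i\|\le e^L$, and suppose that the vectors $B_i\Omega$ are orthonormal and have expected energy
at most $E$. Then
\begin{equation}\label{eq:count}
\log N\le c_0\,(bE+\epsilon L)+C_\epsilon\,r^db^{1-k}.
\end{equation}
\end{theorem}
\begin{proof}
We choose a function $\tau$ that is of order $b$ near the localization region and grows with slope of
order $\epsilon$ outside it. Let $\varrho(\xb)=\max_i(|x^i|-r)_+$. By \cite[Ch.~VI, Thm~2]{Stein}, the
distance to a closed set $F\subset\RR^{d+1}$ is comparable to a function $\delta_F$, smooth off $F$,
with $|\partial^\alpha\delta_F|\le C_\alpha\delta_F^{1-|\alpha|}$ and all constants independent of $F$.
Take $F=[-r,r]^d\times\{0\}$ and $\tau(\xb)=\epsilon\,\delta_F(\xb,b/\epsilon)$. Then
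\begin{equation}\label{eq:tau}
C_0^{-1}(b+\epsilon\varrho)\le\tau\le C_0(b+\epsilon\varrho)
\end{equation}
for some $C_0\ge1$ depending only on $d$, and $\tau$ is $C\epsilon$-slow. Fix
$\epsilon_0\le1/(8C_0)$ so that $\tau$ is $\gamma$-slow. As $q(\tau)=O(|\xb|^{-d-1})$,
Lemma~\ref{lem:local} applies.

Let $A$ be as in Lemma~\ref{lem:ends}, and put $\sigma=\min(\tau,A)$. Treating the regions
$\varrho\le r$ and $\varrho\ge r$ separately, we find
\begin{equation}\label{eq:I}
I:=\int\sigma\,q(\tau)\,d\xb\le Cr^db^{1-k}
+C_\epsilon\int_1^\infty\frac{\min(\varrho,A)}{\varrho^2}\,d\varrho
\le Cr^db^{1-k}+C_\epsilon(1+\log A).
\end{equation}
Define the weights
\begin{equation}
w_0=\int_{-A}^A(1-u_a-v_a)\,da,\qquad w_e=\int_r^{r+A/\epsilon}u_a^e\,da,
\end{equation}
where $e$ runs over the $2d$ vectors $\pm e_i$, and $u_a^e$ is $u_a$ with $x^1$ replaced by
$e\cdot\xb$. Combining Lemma~\ref{lem:ends} with \eqref{eq:info} and~\eqref{eq:Qint} gives
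\begin{equation}\label{eq:step1}
\tfrac34\log N-2\le2\pi\,\varphi(H^\tau(w_0))+CI .
\end{equation}
Also, $\varphi\le e^{2L}\omega$ on $\Mg_r$, so $S_r(\varphi)\le2L$. Applying~\eqref{eq:lower}
and~\eqref{eq:Qint} in each of the directions $e$, we obtain
\begin{equation}\label{eq:step2}
2\pi\,\varphi(H^\tau(w_e))\le2L+C_\epsilon I .
\end{equation}
Thus the energy far from $O_r$ is limited by the norms of the $B_i$.

It remains to compare the weights. Clearly $0\le w_0\le8\sigma$ and
$0\le\epsilon w_e\le\min(\epsilon\varrho,A)$. At any point, one of the directions $e$ has
$w_e\ge\min(\varrho-4\tau,A/\epsilon)$, while $4\epsilon\tau\le\frac12(b+\epsilon\varrho)$
by~\eqref{eq:tau}. As $b\le A$, it follows that
\begin{equation}
\frac{\sigma}{2C_0}\le b+\epsilon\sum_ew_e\le C\sigma .
\end{equation}
Hence the function
\begin{equation}
w_*=18C_0\Big(b+\epsilon\sum_ew_e\Big)-w_0
\end{equation}
obeys $\sigma\le w_*\le C\sigma$. For $1\le|\alpha|\le s$, each of $\partial^\alpha u_a^e(\xb)$ and
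$\partial^\alpha v_a(\xb)$ is bounded by $C\tau^{-|\alpha|}$, and vanishes unless $a$ lies in an
interval of length $\tau(\xb)$. Therefore $|\partial^\alpha w_*|\le C\sigma\tau^{-|\alpha|}$, and
Lemma~\ref{lem:flux}(b) applies to $g=\sqrt{w_*}$. It gives $H^\tau(w_*)\ge-CI$. Using
$H^\tau(1)=H$, we conclude that
\begin{equation}\label{eq:step3}
\varphi(H^\tau(w_0))\le18C_0\Big(bE+\epsilon\sum_e\varphi(H^\tau(w_e))\Big)+CI .
\end{equation}
Together, \eqref{eq:step1}, \eqref{eq:step2} and~\eqref{eq:step3} yield
$\log N\le C(bE+\epsilon L+1)+C_\epsilon I$. Now insert~\eqref{eq:I}. As $A=C_1(L+r)$, the resulting
multiple of $\log A$ is at most $\epsilon L+C'_\epsilon r$, and~\eqref{eq:count} follows.
\end{proof}

\subsection{Nuclearity}

The coefficients of $E$ and $L$ in~\eqref{eq:count} can be made as small as we wish. This allows us
to approximate $\Xi_{r,\beta}$ very accurately by maps of small rank.

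\begin{theorem}\label{thm:nuc}
Let $\Rg$ be a net with a mass gap, as in Section~\ref{sect:axioms}, in any dimension $n\ge2$.
Suppose that it has a stress-energy tensor obeying a QEI of order $k$. Then for each $0<p\le1$ there
is a constant $C_p$ such that
\begin{equation}
\|\Xi_{r,\beta}\|_p\le\exp\left(C_p\,r^{n-1}\beta^{1-k}\right)\qquad(0<\beta\le1\le r).
\end{equation}
In particular, the Buchholz--Wichmann nuclearity condition holds.
\end{theorem}
\begin{proof}
For an integer $j\ge1$, let
\begin{equation}
f_j(E)=\left(\frac{\sin(\beta E/j)}{\beta E/j}\right)^j,
\end{equation}
which is the Fourier transform of a probability measure on $[-\beta,\beta]$. Let $\Cc_j$ be the
absolutely convex set of vectors $f_j(H)B\Omega$, with $B$ a smooth element of the unit ball of
$\Rg(O_{2r})$. Each such vector equals $B'\Omega$ for a smooth $B'$ in the unit ball of
$\Rg(O_{3r})$. Put $N=\lceil e^{pj/2}\rceil$. We claim that there is a constant $C_p$ for which the
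following holds: if $j\ge C_pr^d\beta^{1-k}$, then all of $\Cc_j$ lies within distance $e^{-j}$ of a
subspace of dimension less than $2N$.

Suppose that there is no such subspace. Then we can choose $\xi_1,\dots,\xi_{2N}\in\Cc_j$, each at
distance more than $e^{-j}$ from the span of its predecessors. Let
$\lambda_1\ge\dots\ge\lambda_{2N}$ be the singular values of the map $\CC^{2N}\to\HH$ with columns
$\xi_i$. Their product is at least $e^{-2Nj}$. Also $\sum_i\lambda_i^2\le2N$, so the product of the
first $N$ is at most $2^{N/2}$. Hence $\lambda_N\ge e^{-2j}/\sqrt2$. The first $N$ left singular
vectors $\psi_i$ are orthonormal. Each is a linear combination of $\xi_1,\dots,\xi_{2N}$ whose
coefficients have $\ell^1$-norm at most
\begin{equation}
\sqrt{2N}/\lambda_N\le2\sqrt N\,e^{2j}\le e^{4j}.
\end{equation}
Thus $\psi_i\in e^{4j}\Cc_j$. As $|f_j(E)|\le(j/\beta E)^j$, we have
$\|(\beta H/j)^j\psi_i\|\le e^{4j}$, so $\langle H\rangle_{\psi_i}\le e^4j/\beta$ by Jensen's
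inequality. Theorem~\ref{thm:count}, with radius $3r$, $L=4j$ and $b=\epsilon\beta$, now gives
\begin{equation}
\tfrac12pj\le c_0(e^4+4)\,\epsilon j+C_\epsilon(3r)^d(\epsilon\beta)^{1-k}.
\end{equation}
Choosing $\epsilon$ so that $c_0(e^4+4)\epsilon\le p/4$, we find $j<C_pr^d\beta^{1-k}$ for a suitable
$C_p$. This proves the claim.

Since $\sin z/z\ge e^{-z}$ on $[0,1]$, we have $f_j(E)\ge e^{-\beta E}$ for $0\le E\le j/\beta$. There
is therefore a contraction $\Gamma_j$ with $\|e^{-\beta H}-\Gamma_jf_j(H)\|\le e^{-j}$. Moreover, if
$B$ lies in the unit ball of $\Rg(O_r)$, then averaging $B$ over small translations shows that
$f_j(H)B\Omega$ is in the closure of $\Cc_j$. By the claim, for each
$j\ge j_0:=\lceil C_pr^d\beta^{1-k}\rceil$ there is an orthogonal projection $\Pi_j$ with
\begin{equation}
\operatorname{rank}\Pi_j\le4e^{pj/2},\qquad\|(1-\Pi_j)\Xi_{r,\beta}\|\le2e^{-j}.
\end{equation}
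Any map $\Xi$ of finite rank into $\HH$ obeys $\|\Xi\|_p^p\le(\operatorname{rank}\Xi)\|\Xi\|^p$, as one
sees by expanding in an orthonormal basis of its range. Writing
$\Xi_{r,\beta}=\Pi_{j_0}\Xi_{r,\beta}+\sum_{j\ge j_0}(\Pi_{j+1}-\Pi_j)\Xi_{r,\beta}$, we obtain
\begin{equation}
\|\Xi_{r,\beta}\|_p^p\le4e^{pj_0/2}+\sum_{j\ge j_0}8e^{p(j+1)/2}\,(4e^{-j})^p .
\end{equation}
The series is bounded by a constant depending only on $p$. As $r^d\beta^{1-k}\ge1$, the theorem
follows after increasing $C_p$.
\end{proof}

Smaller regions and larger values of $\beta$ are covered as well, because $\|\Xi_{r,\beta}\|_p$ is
nondecreasing in $r$ and nonincreasing in $\beta$.

\subsection{Split inclusions and applications}

Buchholz, D'Antoni and Fredenhagen~\cite{BDF} proved that a bound
$\|\Xi_{r,\beta}\|_1\le e^{(\beta_0/\beta)^j}$ for small $\beta$, with $\beta_0$ and $j$ allowed to
depend on $r$, implies the split property (see also \cite[\S2]{Few16}). We therefore have:

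\begin{corollary}\label{cor:split}
Under the hypotheses of Theorem~\ref{thm:nuc}, the inclusion $\Rg(O)\subset\Rg(\tilde O)$ is split
for all bounded open regions with $\overline O\subset\tilde O$.
\end{corollary}

No restriction is placed on the shape of the regions or on the width of the collar between them. In
particular, all splitting distances vanish, and the consequences of the split
property~\cite{DL,BDF} become available. We mention two further applications.

\paragraph{Thermal states}
The bound of Theorem~\ref{thm:nuc} is polynomial in both $r$ and $\beta^{-1}$ in the exponent. It is
thus of the kind from which Buchholz and Junglas~\cite{BJ} construct KMS states at every positive
temperature, on the $C^*$-algebra generated by the local observables that are norm continuous under
translations. We make no claim that these states are locally normal.

\paragraph{Curved spacetimes}
We adopt the terminology of~\cite{Few15}. Let $(\mathscr A,\mathscr S)$ be a locally covariant QFT
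with states, obeying local quasi-equivalence. A \emph{regular Cauchy pair} $(G_1,G_2)$ in a globally
hyperbolic spacetime $\Mb$ consists of nonempty, open, relatively compact subsets of a smooth
spacelike Cauchy surface $\Sigma$, with $\overline{G_1}\subset G_2$ and $\overline{G_2}\ne\Sigma$. A
state is \emph{split} for the pair if the von Neumann algebras of the Cauchy developments
$D_\Mb(G_1)$ and $D_\Mb(G_2)$ form a split inclusion in its GNS representation. Theorem~3.7
of~\cite{Few15} states that, if some state in $\mathscr S(\Nb)$ is split for all regular Cauchy pairs
in $\Nb$, then the same is true of every state in $\mathscr S(\Mb)$, whenever $\Mb$ and $\Nb$ have
oriented-diffeomorphic Cauchy surfaces.

\begin{corollary}\label{cor:curved}
Suppose that the state space of Minkowski space contains a state whose GNS net obeys the hypotheses
of Theorem~\ref{thm:nuc}. Let $(G_1,G_2)$ be a regular Cauchy pair in any globally hyperbolic
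spacetime $\Mb$, such that $\overline{G_2}$ has an open neighbourhood $V$ in $\Sigma$ admitting an
orientation-preserving embedding in $\RR^{n-1}$. Then every state in $\mathscr S(\Mb)$ is split for
$(G_1,G_2)$.
\end{corollary}
\begin{proof}
We may assume that $V$ has finitely many components. Let $\Nb$ be the Cauchy development in Minkowski
space of an embedded copy of $V$ in the hyperplane $t=0$. For any regular Cauchy pair in $\Nb$, the
development of the inner set has compact closure within that of the outer set. By
Corollary~\ref{cor:split}, the corresponding inclusion is split in the vacuum representation.

The GNS representation of a state in $\mathscr S$ contains a dense set of vectors whose states
belong to $\mathscr S$, and these restrict to states in $\mathscr S$ on any subspacetime. By local
quasi-equivalence, a split inclusion within a subspacetime is therefore unaffected by passing between
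a state and its restriction. So the restriction of the vacuum to $\Nb$ is split for all regular Cauchy
pairs. The theorem just quoted transfers this property to all states of the spacetime $D_\Mb(V)$, and
hence every state in $\mathscr S(\Mb)$ is split for $(G_1,G_2)$.
\end{proof}

This covers all regular Cauchy pairs if $\Sigma$ is diffeomorphic to $\RR^{n-1}$ or $S^{n-1}$, and all
pairs lying within a coordinate chart in general. The only dynamical input is a QEI and a mass gap in
flat spacetime.

\section{Discussion of the hypotheses}\label{sect:models}

We first check Definition~\ref{def:QEI} in the models that motivated the problem. Consider a minimally
coupled scalar field $\phi$ of mass $M>0$. Classically, $T^{\mu\nu}\ell_\mu\ell'_\nu$ is a nonnegative
quadratic form in $(\partial\phi,M\phi)$, and so a sum of squares. The argument of~\cite{FE,Few00},
applied on each line of constant $\xb$, gives
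\begin{equation}
T^{\mu\nu}(g^2)\ell_\mu\ell'_\nu\ge-C\int d\xb\int_M^\infty u^n\,|\hat g(u,\xb)|^2\,du,
\end{equation}
where the Fourier transform is taken in time and $C$ is independent of $M$. For $g$ as in
Definition~\ref{def:QEI}, we have $|\hat g(u,\xb)|\le C\tau(1+\tau u)^{-s}$. If $2s>n+1$, the
right-hand side is therefore at least $-C(1+M\tau)^{n+1-2s}$, and the QEI holds with $k=n$.
Theorem~\ref{thm:nuc} then recovers the form $\exp(C(r/\beta)^{n-1})$ of the known free field
estimate~\cite{BW}.

Now take a tower of such fields, with masses bounded away from zero and $O(u^j)$ of them below $u$.
Summing the bounds, with $s$ large enough, gives a QEI of order $k=n+j$. The resulting exponent
$r^{n-1}\beta^{1-n-j}$ has the same scaling as the logarithm of the partition function of the
corresponding ideal gas. Thus the general theorem reproduces the link between QEIs and nuclearity
found for these models in~\cite{Few16}.

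For interacting theories, Definition~\ref{def:QEI} is a substantial assumption, and we have not
verified it in any new model. It does, however, involve only spacetime averages. These were proposed
in~\cite{FH} as the appropriate setting for interacting QEIs, in view of the obstacles to bounds along
worldlines. Moreover, it is enough that one stress-energy tensor obey the inequality, so improvement
terms may be chosen freely.

Finally, the mass gap cannot simply be dropped. Morinelli, Tanimoto and Weiner~\cite{MTW} constructed
a diffeomorphism covariant net on two-dimensional Minkowski space that fails to have the split
property, and hence fails to be nuclear. Its stress-energy tensor is traceless, with chiral components
obeying the QEI of~\cite{FH}, so~\eqref{eq:QEI} holds with $k=n=2$. In our argument, the obstruction
is visible in the term $\log A$ of~\eqref{eq:I}. Each doubling of the distance contributes a fixed
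amount to the entropy bound, and the gap is what allows the sweep to be stopped at a distance of order
$L+r$.

\section{Summary}\label{sect:summary}

We have shown that a state-independent quantum dominant energy inequality implies the
Buchholz--Wichmann nuclearity condition for any massive theory, with an extensive bound whose
temperature dependence is fixed by the short-distance behaviour of the inequality. For such theories
nuclearity and the split property need not be postulated, and the spacetime deformation results
of~\cite{Few15} extend the split property to curved spacetimes. The central step is
Theorem~\ref{thm:info}, which turns a lower bound on energy density into an upper bound on entropy
density.

Three questions remain open here. The first is whether the mass gap can be removed when $n\ge3$. The
second is whether a QEI for the energy density alone, or a state-dependent one, would suffice. The
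third is whether the topological condition in Corollary~\ref{cor:curved} is necessary.

\begin{thebibliography}{99}\small

\bibitem{AHR} H.~Araki, K.~Hepp and D.~Ruelle, On the asymptotic behaviour of Wightman functions in space-like directions, Helv.\ Phys.\ Acta \textbf{35} (1962) 164.

\bibitem{Bek} J.~D.~Bekenstein, Energy cost of information transfer, Phys.\ Rev.\ Lett.\ \textbf{46} (1981) 623.

\bibitem{BC} D.~D.~Blanco and H.~Casini, Localization of negative energy and the Bekenstein bound, Phys.\ Rev.\ Lett.\ \textbf{111} (2013) 221601.

\bibitem{Bor} H.-J.~Borchers, The CPT-theorem in two-dimensional theories of local observables, Commun.\ Math.\ Phys.\ \textbf{143} (1992) 315.

\bibitem{BFV} R.~Brunetti, K.~Fredenhagen and R.~Verch, The generally covariant locality principle, Commun.\ Math.\ Phys.\ \textbf{237} (2003) 31.

\bibitem{BDF} D.~Buchholz, C.~D'Antoni and K.~Fredenhagen, The universal structure of local algebras, Commun.\ Math.\ Phys.\ \textbf{111} (1987) 123.

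\bibitem{BJ} D.~Buchholz and P.~Junglas, On the existence of equilibrium states in local quantum field theory, Commun.\ Math.\ Phys.\ \textbf{121} (1989) 255.

\bibitem{BW} D.~Buchholz and E.~H.~Wichmann, Causal independence and the energy-level density of states in local quantum field theory, Commun.\ Math.\ Phys.\ \textbf{106} (1986) 321.

\bibitem{Cas} H.~Casini, Relative entropy and the Bekenstein bound, Class.\ Quantum Grav.\ \textbf{25} (2008) 205021.

\bibitem{CF} F.~Ceyhan and T.~Faulkner, Recovering the QNEC from the ANEC, Commun.\ Math.\ Phys.\ \textbf{377} (2020) 999.

\bibitem{Connes} A.~Connes, On the spatial theory of von Neumann algebras, J.\ Funct.\ Anal.\ \textbf{35} (1980) 153.

\bibitem{DDFL} C.~D'Antoni, S.~Doplicher, K.~Fredenhagen and R.~Longo, Convergence of local charges and continuity properties of $W^*$-inclusions, Commun.\ Math.\ Phys.\ \textbf{110} (1987) 325.

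\bibitem{DL} S.~Doplicher and R.~Longo, Standard and split inclusions of von Neumann algebras, Invent.\ Math.\ \textbf{75} (1984) 493.

\bibitem{Few00} C.~J.~Fewster, A general worldline quantum inequality, Class.\ Quantum Grav.\ \textbf{17} (2000) 1897.

\bibitem{Few07} C.~J.~Fewster, Quantum energy inequalities and stability conditions in quantum field theory, in \emph{Rigorous Quantum Field Theory}, Progr.\ Math.\ \textbf{251} (Birkh\"auser, 2007).

\bibitem{Few15} C.~J.~Fewster, The split property for locally covariant quantum field theories in curved spacetime, Lett.\ Math.\ Phys.\ \textbf{105} (2015) 1633; arXiv:1501.02682.

\bibitem{Few16} C.~J.~Fewster, The split property for quantum field theories in flat and curved spacetimes, Abh.\ Math.\ Semin.\ Univ.\ Hambg.\ \textbf{86} (2016) 153.

\bibitem{FE} C.~J.~Fewster and S.~P.~Eveson, Bounds on negative energy densities in flat spacetime, Phys.\ Rev.\ D \textbf{58} (1998) 084010.

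\bibitem{FH} C.~J.~Fewster and S.~Hollands, Quantum energy inequalities in two-dimensional conformal field theory, Rev.\ Math.\ Phys.\ \textbf{17} (2005) 577.

\bibitem{FOP} C.~J.~Fewster, I.~Ojima and M.~Porrmann, $p$-nuclearity in a new perspective, Lett.\ Math.\ Phys.\ \textbf{73} (2005) 1.

\bibitem{FP} C.~J.~Fewster and M.~J.~Pfenning, Quantum energy inequalities and local covariance I, J.\ Math.\ Phys.\ \textbf{47} (2006) 082303.

\bibitem{Ford} L.~H.~Ford, Quantum coherence effects and the second law of thermodynamics, Proc.\ R.\ Soc.\ Lond.\ A \textbf{364} (1978) 227.

\bibitem{FrHe} K.~Fredenhagen and J.~Hertel, Local algebras of observables and pointlike localized fields, Commun.\ Math.\ Phys.\ \textbf{80} (1981) 555.

\bibitem{HT} A.~G.~Henriques and J.~E.~Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.

\bibitem{HP} F.~Hiai and D.~Petz, The proper formula for relative entropy and its asymptotics in quantum probability, Commun.\ Math.\ Phys.\ \textbf{143} (1991) 99.

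\bibitem{HL} S.~Hollands and R.~Longo, A new proof of the QNEC, arXiv:2503.04651.

\bibitem{HLM} S.~Hollands, R.~Longo and G.~Morsella, A quantum dominant energy condition, arXiv:2608.01814.

\bibitem{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I} (Springer, 1983).

\bibitem{JOPS} V.~Jak\v si\'c, Y.~Ogata, C.-A.~Pillet and R.~Seiringer, Quantum hypothesis testing and non-equilibrium statistical mechanics, Rev.\ Math.\ Phys.\ \textbf{24} (2012) 1230002.

\bibitem{Longo} R.~Longo, A Bekenstein-type bound in QFT, arXiv:2409.14408.

\bibitem{MTW} V.~Morinelli, Y.~Tanimoto and M.~Weiner, Conformal covariance and the split property, Commun.\ Math.\ Phys.\ \textbf{357} (2018) 379.

\bibitem{ON} T.~Ogawa and H.~Nagaoka, Strong converse and Stein's lemma in quantum hypothesis testing, IEEE Trans.\ Inform.\ Theory \textbf{46} (2000) 2428.

\bibitem{OP} M.~Ohya and D.~Petz, \emph{Quantum Entropy and Its Use} (Springer, 1993).

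\bibitem{Req} M.~Requardt, Symmetry conservation and integrals over local charge densities in quantum field theory, Commun.\ Math.\ Phys.\ \textbf{50} (1976) 259.

\bibitem{Stein} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions} (Princeton University Press, 1970).

\bibitem{Wall} A.~C.~Wall, Lower bound on the energy density in classical and quantum field theories, Phys.\ Rev.\ Lett.\ \textbf{118} (2017) 151601.

\end{thebibliography}

\end{document}
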